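# The directed landscape from a deformation of the Wishart ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dieker and Warren proved that the largest eigenvalue of a growing complex Wishart matrix has the law of exponential last-passage percolation along a line. We construct a family of random matrix products, indexed by $\beta\in(0,\infty)$, that joins the Wishart model ($\beta\to0$) to last-passage percolation ($\beta\to\infty$). For every $\beta$, the normalized logarithms of the squared singular values have exactly the Wishart law. Our main theorem is that for every $\beta>0$ the largest singular values, taken jointly over all rectangles, converge to the directed landscape. This fails for the Wishart model itself. At $\beta=1$ the model is a mesh of independent Haar $2\times2$ unitaries. The theorem also gives the full KPZ scaling limit of a directed polymer whose weights have uniformly random complex phases.

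## 1. Introduction

### 1.1 Previous results

Johansson [J] showed that an exponential last-passage time has the law of the largest eigenvalue of a complex Wishart matrix. The identity holds for the whole process obtained by adding columns [FR, De]. Dieker and Warren [DW] proved this with arbitrary row and column parameters, as conjectured by Borodin and Péché [BP]. There are similar one-parameter identities for products of truncated unitary matrices [BGS, BS].

These identities see only one-dimensional slices of the last-passage field. Ferrari and Frings [FF] showed that connections of this kind hold along space-like paths but not in general. The scaling limit of the whole field is the directed landscape $\mathcal L(x,s;y,t)$ of Dauvergne, Ortmann and Virág [DOV]. They remark that even its fixed-time marginal, the Airy sheet, "seems to be fundamentally different from random matrix limits."

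Convergence to $\mathcal L$ is known for integrable last-passage models [DOV, DV], the KPZ equation [W], the log-gamma polymer [Z], colored ASEP and the stochastic six-vertex model [ACH], and the models of [DZ]. These results use positive weights or an (at least approximately) monotone coupling. For sums over directed paths with random signs or phases, KPZ behavior has long been studied numerically in connection with Anderson localization [MKSW, PSO, MGL]. I know of no earlier proof of it for such a model.

### 1.2 The model

A vertex $v=(i,j)\in\mathbb Z^2$ lies in row $i$ and column $j$. It carries an exponential variable $W_v$ of rate $\pi_i+\hat\pi_j>0$ and three uniform angles $\theta_v,\alpha_v,\alpha'_v$. All these variables are independent. The model is *homogeneous* if all rates equal 1. For $\beta>0$ put

$$
c_v=e^{\beta W_v/2},\qquad z_v=(e^{\beta W_v}-1)^{1/2}e^{\mathrm i\theta_v},\qquad
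g_v=\begin{pmatrix}e^{\mathrm i\alpha_v}&0\\0&e^{\mathrm i\alpha'_v}\end{pmatrix}\begin{pmatrix}c_v&z_v\\ \bar z_v&c_v\end{pmatrix}.
$$

The gate $g_v$ maps complex amplitudes on the (left, bottom) edges of $v$ to amplitudes on its (right, top) edges. Composing the gates in a rectangle $R$ gives

$$
\begin{pmatrix}\text{right}\\ \text{top}\end{pmatrix}=\begin{pmatrix}T&B\\A^*&K\end{pmatrix}\begin{pmatrix}\text{left}\\ \text{bottom}\end{pmatrix}.
$$

Every entry is a sum over up-right paths of products of gate entries. Each gate preserves the form $|\text{horizontal}|^2-|\text{vertical}|^2$, so

$$
T^*T=I+AA^*,\quad KK^*=I+A^*A,\quad TT^*=I+BB^*,\quad BK^*=TA. \tag{1}
$$

The matrix $T$ is a product of independent triangular matrices, one for each column. Its diagonal satisfies $|T_{ii}|^2=\exp(\beta\sum_jW_{ij})$. The same holds for $K$ with rows and columns exchanged.

Let $\sigma_1>\sigma_2>\cdots$ be the nonzero singular values of $A$. Define

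$$
\lambda_k(R)=\beta^{-1}\log(1+\sigma_k^2),\qquad H(R)=\lambda_1(R)=\beta^{-1}\log\|T\|^2 .
$$

Let $Z(R)$ be the sum over paths that enter the bottom-left vertex from the left and leave the top-right vertex upward. This is a polymer partition function with random phases.

Three values of $\beta$ are special.

* **$\beta\to0$.** Only paths with one turn contribute to $\lim\beta^{-1/2}A$. The limit has independent entries $\sqrt{W_v}\times(\text{uniform phase})$. These are complex Gaussians of variance $1/(\pi_i+\hat\pi_j)$, so $\lambda(R)$ tends to the generalized Wishart spectrum of [DW].
* **$\beta\to\infty$.** Here $c_v\sim|z_v|\sim e^{\beta W_v/2}$, and distinct paths almost surely have distinct total weights. So $H(R)$ tends to the last-passage time $G(R)$, the largest weight of an up-right path in $R$.
* **$\beta=1$, homogeneous.** Solve the gate relation for (right, bottom) in terms of (left, top). The resulting matrix is
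$$
\operatorname{diag}(e^{\mathrm i\alpha},1)\;\frac1c\begin{pmatrix}1&z\\-\bar z&1\end{pmatrix}\operatorname{diag}(1,e^{-\mathrm i\alpha'}).
$$
It is Haar distributed on $U(2)$, because $c^{-2}$ is uniform on $[0,1]$. So $R$ is a rectangular mesh of independent Haar gates, that is, a causal diamond in a brickwork circuit. By (1), its left-to-right transmission matrix is $T-BK^{-1}A^*=(T^*)^{-1}$. The smallest transmission eigenvalue is therefore $e^{-H(R)}$.

### 1.3 Results

**Theorem 1.** *For all $\beta,\pi,\hat\pi$ and $N$, the process $n\mapsto\lambda([1,N]\times[1,n])$ has the law of the nonzero eigenvalues of the generalized Wishart process of* [DW].

Letting $\beta\to\infty$ recovers the Dieker–Warren theorem. At $\beta=1$, the negative logarithms of the nontrivial transmission eigenvalues of a Haar mesh form exactly a Laguerre unitary ensemble.

Now take the homogeneous model. For lattice points $u<v$ (strictly, in both coordinates), let $R(u,v)=(u_1,v_1]\times(u_2,v_2]$ and

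$$
h_n(u,v)=\frac{H(R(u,v))-2|v-u|_1}{2^{4/3}n^{1/3}} .
$$

Put $(x,s)_n=(\lfloor ns\rfloor,\lfloor ns\rfloor+\lfloor2^{5/3}n^{2/3}x\rfloor)$ and $\mathcal H_n(x,s;y,t)=h_n((x,s)_n,(y,t)_n)$.

**Theorem 2 (main theorem).** *Fix $\beta>0$, or more generally let $\beta=\beta_n$ satisfy $\beta_nn^{1/3}/\log^2n\to\infty$. Then $\mathcal H_n\to\mathcal L$ in law, uniformly on compact subsets of $\mathbb R^4_\uparrow=\{(x,s;y,t):s<t\}$. The same holds with $\beta^{-1}\log|Z|^2$ in place of $H$.*

In particular, the smallest transmission eigenvalues of a Haar mesh converge jointly to the directed landscape. The deformation is necessary.

**Proposition 3.** *The finite-dimensional distributions of $\mathcal H_n$ do not converge to those of $\mathcal L$ when $\beta=0$, that is, when $H(R)$ is the squared norm of the submatrix $R$ of an array of independent standard complex Gaussians.*

We do not treat the window $0<\beta_n=O(n^{-1/3}\log^2n)$.

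### 1.4 Method

A change of measure in the spirit of [DW] shows that, given two families of singular values, the singular vectors are described by independent uniform phases. Jensen's formula then bounds the conditional mean of $H$ from below by a last-passage time. The two have the same law, which forces them to be close. No upper bound on the interfering sum is needed at fixed $\beta$.

Interpolating between Hermitian and tropical problems through triangular matrices is an idea I take from [BJ, APS]. The last-passage formula in Lemma 10 is a version of the down-the-middle isometry of Dauvergne and Syed [DS]. We derive it here from the matrix model.

## 2. Known facts used in the proofs

**(F1) Interlacing** [Ba, De]. For $A\in\mathbb C^{P\times Q}$, record the nonzero squared singular values $x^{p,q}$ of its top-left $p\times q$ submatrices with $p=P$ or $q=Q$. These arrays fill the cone $\mathcal C$ defined by positivity and interlacing of neighbors. Lebesgue measure pushes forward to a constant multiple of Lebesgue measure on $\mathcal C$.

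(For $P\le Q$, the vector $x=x^{P,Q}$ has density proportional to $\Delta(x)^2\prod x_k^{Q-P}$, with $\Delta$ the Vandermonde determinant. Given $x$, the two Gelfand–Tsetlin patterns are independent and uniform, on polytopes of volumes proportional to $\Delta(x)$ and $\Delta(x)\prod x_k^{Q-P}$.)

**(F2) Tails** ([LR] and Gaussian concentration). Let $\Xi$ be the squared norm of a $p\times q$ standard complex Gaussian matrix. Then $\Xi/(\sqrt p+\sqrt q)^2\to1$ in probability as $p,q\to\infty$. For $|p-q|\le Cp^{2/3}$, each moment of $(\Xi-2p-2q)/p^{1/3}$ is uniformly bounded.

**(F3) The landscape** [DOV, DV]. With $G$ in place of $H$, the field $\mathcal H_n$ converges in law to $\mathcal L$, uniformly on compact sets. The field $\mathcal L$ is continuous, is independent over non-overlapping time intervals, and satisfies
$$\mathcal L(x,r;y,t)=\max_z\,[\mathcal L(x,r;z,s)+\mathcal L(z,s;y,t)].$$
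Also $\mathcal L(x,s;y,t)$ has the law of $(t-s)^{1/3}\chi-(x-y)^2/(t-s)$, where $\chi$ is GUE Tracy–Widom.

**(F4) The Airy line ensemble.** Let $\mu_k(t)$ be the $k$th squared singular value of the first $N+t$ columns of a standard complex Gaussian array with $N$ rows. By [DW, Theorem 3.1 and Lemma 4.1] and [DNV],
$$
\frac{\mu_k(t)-4N-2t}{2^{4/3}N^{1/3}},\qquad t=\lfloor2^{5/3}N^{2/3}x\rfloor,
$$
converges in law, jointly in $k$ and uniformly for $x$ in compact sets, to the parabolic Airy line ensemble $\mathcal A_1>\mathcal A_2>\cdots$. Define
$$
\mathcal A[k,x]=\mathcal A_1(x)-\mathcal A_k(0)-\min_{0\le t_{k-1}\le\dots\le t_1\le x}\ \sum_{j<k}(\mathcal A_j-\mathcal A_{j+1})(t_j).
$$
For fixed $x>0$, $\mathcal A[k,x]/\sqrt k\to2\sqrt{2x}$ in probability [DOV, Section 6].

We also need an elementary lemma.

**Lemma 4.** *Let $P$ be a polynomial in $r$ independent uniform phases, of degree at most one in each. Let $\gamma\ne0$ be any of its coefficients. Then*
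$$
\mathbb E\log|P|\ge\log|\gamma|,\qquad \mathbb P(|P|\le\varepsilon|\gamma|)\le C^r\sqrt\varepsilon .
$$

*Proof.* For one uniform phase $\zeta$ we have $\mathbb E\log|a+b\zeta|=\log\max(|a|,|b|)$ and $\mathbb E|a+b\zeta|^{-1/2}\le C\max(|a|,|b|)^{-1/2}$. Integrate one variable at a time. For the second bound, finish with Markov's inequality. ∎

## 3. The exact law

In this section and in Section 5, rows are numbered from the top. Write $[p]=\{1,\dots,p\}$. Let $A_{ij}$ be the conjugate of the sum over paths from the left end of row $i$ to the top of column $j$. These paths stay in $[i]\times[j]$. Hence the matrices $A$ of the rectangles $[p]\times[q]$ are corner submatrices of a single array.

Write $\lambda^{p,q}$ and $H^{p,q}$ for the quantities attached to $[p]\times[q]$, and set them to zero for empty rectangles. Write $|\lambda|=\sum_k\lambda_k$. Taking determinants in (1) gives
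$$
|\lambda^{p,q}|=\sum_{v\in[p]\times[q]}W_v. \tag{2}
$$

For a Young diagram $Y$ with row lengths $Y_i$ and column lengths $Y'_j$, the hook length is $\operatorname{hk}(i,j)=(Y_i-i+1)+(Y'_j-j)$.

**Lemma 5.** *Given the angles $\alpha,\alpha'$, the map $(z_v)_{v\in Y}\mapsto(A_v)_{v\in Y}$ is a bijection of $\mathbb C^Y$, and $(A_v)_{v\in Y}$ has Lebesgue density*
$$
\mathrm{const}\cdot\exp\Big(-\sum_{(i,j)\in Y}\big(\pi_i+\hat\pi_j+\beta\operatorname{hk}(i,j)\big)W_{ij}\Big). \tag{3}
$$

*Proof.* Exactly one path contributing to $A_{ij}$ visits $(i,j)$. It runs along row $i$ and then up column $j$. Therefore
$$
A_{ij}=(\text{fixed phase})\cdot z_{ij}\prod_{j'<j}c_{ij'}\prod_{i'<i}c_{i'j}+\big(\text{a function of the other } z_v,\ v\in[i]\times[j]\big).
$$
The map is triangular, hence bijective. Its real Jacobian contains $c_v^2$ once for each cell of $Y$ to the right of $v$ in its row, and once for each cell below $v$ in its column. Finally, $d^2z_v=\frac\beta2c_v^2\,dW_v\,d\theta_v$. ∎

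The hook length is a function of $i$ plus a function of $j$. So the exponent in (3) is a linear combination of the row sums and column sums of $W$ in $Y$. For a rectangle, (1) and Cholesky factorization show that the row sums are functions of $AA^*$ and the column sums are functions of $A^*A$. In particular the density does not depend on $\alpha,\alpha'$.

**Proposition 6.** *For $Y=[P]\times[Q]$, the array $(\lambda^{p,q}:p=P\text{ or }q=Q)$ has density on $\mathcal C$ proportional to*
$$
\exp\Big(-\sum_i\pi_i\big(|\lambda^{i,Q}|-|\lambda^{i-1,Q}|\big)-\sum_j\hat\pi_j\big(|\lambda^{P,j}|-|\lambda^{P,j-1}|\big)\Big).
$$
*In particular, its law does not depend on $\beta$.*

*Proof.* By (2), the density (3) is a function of this array. Apply (F1) and substitute $x=e^{\beta\lambda}-1$. The substitution has Jacobian $\mathrm{const}\cdot\exp(\beta\sum|\lambda^{p,q}|)$, with the sum over the rectangles in the array. The cell $(i,j)$ lies in exactly $(P-i)+(Q-j)+1=\operatorname{hk}(i,j)$ of them. By (2), this Jacobian cancels the hook term in (3). ∎

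Letting $\beta\to0$ proves **Theorem 1**. Letting $\beta\to\infty$ shows that the values $H^{p,q}$ in this array have the joint law of the corresponding last-passage times.

From now on the model is homogeneous, so the density is proportional to $e^{-|\lambda^{P,Q}|}$. The array $d_k^{p,q}=p+q-2k+1$, $k\le\min(p,q)$, lies in $\mathcal C$ and has $|d^{P,Q}|=PQ$. Thus $\mathcal C+\varepsilon d$ has probability $e^{-\varepsilon PQ}$. For $P\le Q$ this gives
$$
\mathbb P\big(\lambda^{P,q}_k-\lambda_k^{P,q-1}\ge\varepsilon\text{ for all }k\le P<q\le Q\big)\ge e^{-\varepsilon PQ}. \tag{4}
$$

## 4. Cancellation is limited

We always have $|Z(R)|^2\le\|A\|^2\le e^{\beta H(R)}$.

**Lemma 7.** *Let $0<\varepsilon<1$ and $\rho=\varepsilon(1-e^{-\beta\varepsilon})$. For any rectangle $R$ and any $u<v<w$, each of the following holds with probability at least $1-C\sqrt\varepsilon$, where $C$ is absolute:*

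(a) $|Z(R)|^2\ge\rho^3e^{\beta H(R)}$;

(b) $H(R(u,w))\ge H(R(u,v))+H(R(v,w))+8\beta^{-1}\log\rho$.

*Proof.* (a) Take $R=[p]\times[q]$ as in Section 3, so that $|Z|=|A_{pq}|$. Let $A=\sum_k\sigma_k\phi_k\psi_k^*$ be the singular value decomposition. Multiplying the first term by a phase preserves Lebesgue measure, $AA^*$ and $A^*A$. It therefore preserves the law of $A$. By Lemma 4,
$$
|A_{pq}|\ge\varepsilon\sigma_1|\phi_1(p)||\psi_1(q)|
$$
with probability at least $1-C\sqrt\varepsilon$.

Let $\tilde\sigma_1$ be the norm of $A$ with row $p$ deleted. Applying that matrix to $\psi_1$ gives $\tilde\sigma_1^2\ge\sigma_1^2(1-|\phi_1(p)|^2)$. Hence
$$
|\phi_1(p)|^2\ge1-\tilde\sigma_1^2/\sigma_1^2\ge1-e^{-\beta(H^{p,q}-H^{p-1,q})}.
$$
There is a symmetric bound for $|\psi_1(q)|^2$. Also $\sigma_1^2=e^{\beta H^{p,q}}(1-e^{-\beta H^{p,q}})$.

Each of $H^{p,q}$, $H^{p,q}-H^{p-1,q}$ and $H^{p,q}-H^{p,q-1}$ has the law of its last-passage counterpart. That counterpart is at least the weight of one corner vertex. So all three exceed $\varepsilon$ with probability at least $1-3\varepsilon$, which proves (a).

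(b) Let $v'$ be the vertex directly above $v$. The sum $Z(R(u,w))$ has degree at most one in each of $e^{\mathrm i\alpha'_v}$ and $e^{\mathrm i\alpha_{v'}}$. The coefficient of their product collects the paths that go up from $v$ and then right from $v'$. Its modulus is
$$|Z(R(u,v))|\,|z_{v'}|\,|Z(R(v,w))|.$$
Apply Lemma 4, apply (a) twice, and use $|z_{v'}|^2\ge1-e^{-\beta\varepsilon}$ on the event $W_{v'}\ge\varepsilon$. ∎

## 5. Coupling with last-passage percolation

Fix $N$ and $m$. We study the rectangles
$$R_{a,b}=[N+b]\times[N+a],\qquad1\le a,b\le m.$$
They arise from a square by adding $a$ columns on the right and $b$ rows below, so both endpoints of the paths vary. Put
$$
Y=([N]\times[N+m])\cup([N+m]\times[N]),\qquad \mu(t)=\lambda^{N,N+t},\qquad\nu(t)=\lambda^{N+t,N},
$$
for $0\le t\le m$. Both $\mu$ and $\nu$ have the law in (F4), and $\mu(0)=\nu(0)$.

### 5.1 Removing the corner

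In $R_{a,b}$, consider the submatrix of $B$ with inputs in the first $N$ columns and outputs in the first $N$ rows. Write it as $S_{a,b}+S'_{a,b}$, where $S_{a,b}$ collects the paths that stay in $Y$.

Every remaining path uses exactly one of the phases $e^{\mathrm i\alpha'_{(N+1,j)}}$ with $j>N$. Rotating these phases by a common angle preserves the law, fixes the gates in $Y$, and rotates $S'_{a,b}$. Evaluate $S_{a,b}+S'_{a,b}$ between unit vectors that realize $\|S_{a,b}\|$, and apply Lemma 4. Since $\|T\|\ge\|B\|$, we obtain
$$
\mathbb E[H(R_{a,b})\mid\text{gates in }Y]\ge\beta^{-1}\log\|S_{a,b}\|^2. \tag{5}
$$

Let $T_t$ be the block $T$ of $[N]\times[N+t]$, and let $K_t$ be the block $K$ of $[N+t]\times[N]$. Put $M_t=T_t^*T_t$ and $M'_t=K_tK_t^*$. Let $A_0,B_0$ be the blocks of the square.

A path in $Y$ crosses the added rows, then the square, then the added columns. So $S_{a,b}=(T_aT_0^{-1})B_0(K_0^{-1}K_b)$. By (1) this equals $T_aA_0(M'_0)^{-1}K_b$. Therefore
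$$
\|S_{a,b}\|=\big\|M_a^{1/2}A_0(I+A_0^*A_0)^{-1}(M'_b)^{1/2}\big\|. \tag{6}
$$
By (1), this is a function of $(A_v)_{v\in Y}$.

### 5.2 Independent phases

Fix a step $t\ge1$ and write $\Lambda_j=e^{\beta\mu_j(t-1)}$ and $\tilde\Lambda_j=e^{\beta\mu_j(t)}$. Almost surely $\tilde\Lambda_1>\Lambda_1>\tilde\Lambda_2>\dots>\Lambda_N$. There is a unique positive vector $w$ such that $\operatorname{diag}\Lambda+ww^{\mathsf T}$ has spectrum $\tilde\Lambda$. It is determined by
$$
1-\sum_l\frac{w_l^2}{x-\Lambda_l}=\prod_j\frac{x-\tilde\Lambda_j}{x-\Lambda_j}.
$$

Let $O_t$ be the orthogonal matrix whose $k$th column is the normalization of the eigenvector $(w_l/(\tilde\Lambda_k-\Lambda_l))_l$. Taking the residue at $\Lambda_l$ and the derivative at $\tilde\Lambda_k$ in the last identity gives
$$
(O_t)_{lk}^2=\prod_{j\ne k}\frac{|\Lambda_l-\tilde\Lambda_j|}{|\tilde\Lambda_k-\tilde\Lambda_j|}\ \prod_{j\ne l}\frac{|\tilde\Lambda_k-\Lambda_j|}{|\Lambda_l-\Lambda_j|}. \tag{7}
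$$

Define $O'_t$ in the same way from $\nu$. Let $D$ be the positive diagonal matrix with $D_{kk}^2=e^{-\beta\mu_k(0)}(1-e^{-\beta\mu_k(0)})$. Let $\Phi_t,\Phi'_t$ be diagonal matrices of independent uniform phases, independent of $(\mu,\nu)$. Reading exponentials of vectors as diagonal matrices, put
$$
X_{a,b}=e^{\beta\mu(a)/2}\,(\Phi_1O_1\cdots\Phi_aO_a)^*\,D\,(\Phi'_1O'_1\cdots\Phi'_bO'_b)\,e^{\beta\nu(b)/2}.
$$

**Proposition 8.** *The law of $(\mu,\nu)$ does not depend on $\beta$. The triples $(\mu,\nu,(\|S_{a,b}\|)_{a,b})$ and $(\mu,\nu,(\|X_{a,b}\|)_{a,b})$ have the same law.*

*Proof.* First give $(A_v)_{v\in Y}$ the standard Gaussian law, and define all quantities through (1) and (6). Take a singular value decomposition $A_0=U_0\Sigma V_0^*$. Then $A_0(I+A_0^*A_0)^{-1}=U_0DV_0^*$.

We have $M_t=M_{t-1}+y_ty_t^*$, where $y_t$ is the new Gaussian column. Suppose $U_{t-1}$ diagonalizes $M_{t-1}$. Then $U_{t-1}^*y_t$ is standard Gaussian and independent of the past. Write it as $\Phi_tw$, separating phases from moduli. The matrix $U_t=U_{t-1}\Phi_tO_t$ diagonalizes $M_t$, and $\mu(t)$ depends only on $\mu(t-1)$ and $w$.

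Treat the new rows in the same way. Substituting into (6) gives $\|S_{a,b}\|=\|X_{a,b}\|$, with phases independent of $(\mu,\nu)$. The construction also shows that $\mu$ and $\nu$ are conditionally independent given $\mu(0)$.

Now return to the true law (3). The first $N$ row sums of $W$ in $Y$ are functions of $M_m$, and the first $N$ column sums are functions of $M'_m$. The other row and column sums are increments of $|\nu|$ and $|\mu|$. Also
$$\sum_{v\in Y}|A_v|^2=\operatorname{tr}M_m+\operatorname{tr}M'_m-\operatorname{tr}M_0-N.$$
So the density relative to the Gaussian law has the form
$$
f_1(M_m)\,f_2(\mu)\,f_3(M'_m)\,f_4(\nu).
$$

Let $U(N)\times U(N)$ act on the first $N$ rows from the left and on the first $N$ columns from the right. This action preserves the Gaussian law, $\mu$, $\nu$ and the norms (6). Its two factors conjugate $M_m$ and $M'_m$ separately. To compute the law of invariant quantities, we may replace the density by its average over the group. That average is a function of $\mu$ times a function of $\nu$.

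Hence the conditional law of the norms given $(\mu,\nu)$ is the same as in the Gaussian case. Moreover $\mu$ and $\nu$ remain conditionally independent given $\mu(0)$. Their separate laws do not depend on $\beta$ by Proposition 6, so neither does their joint law. ∎

### 5.3 The last-passage coefficient

Set $\mu_{N+1}=0$ and define the gaps and their minimal sums
$$
\gamma_j(t)=\mu_j(t-1)-\mu_{j+1}(t)>0,\qquad
\Gamma_k(a)=\min_{1\le t_{k-1}\le\dots\le t_1\le a}\ \sum_{j<k}\gamma_j(t_j).
$$
Define $\gamma'_j$ and $\Gamma'_k$ from $\nu$ in the same way. Put
$$
F_k(a,b)=\mu_1(a)+\nu_1(b)-\mu_k(0)-\Gamma_k(a)-\Gamma'_k(b),\qquad F=\max_{k\le N}F_k .
$$

**Lemma 9.** *Let $\kappa\le N$ and $\eta<1$. Suppose that for all $j\le\kappa$ and $t\le m$ we have $e^{-\beta\gamma_j(t)}\le\eta$ and $\mu_j(t)-\mu_j(t-1)\ge\varepsilon$, and likewise for $\nu$. The entry $(X_{a,b})_{11}$ is a polynomial of degree at most one in each diagonal entry of the $\bar\Phi_t$ and $\Phi'_t$. For each $k\le\kappa$ it has a coefficient of squared modulus at least*
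$$
e^{\beta F_k(a,b)}\,(1-\eta)^{4\kappa m+1}\,(1-e^{-\beta\varepsilon})^{4\kappa}.
$$

*Proof.* We first bound (7) for $k\le l\le\kappa$. If every difference in (7) is replaced by its larger term, the factors with $j>l$ cancel, and those with $j\le l$ give
$$
E_{lk}(t)=\prod_{k\le j<l}\frac{\tilde\Lambda_{j+1}}{\Lambda_j}=\exp\Big(-\beta\sum_{k\le j<l}\gamma_j(t)\Big). \tag{8}
$$

For $j>l$, each ratio $(\tilde\Lambda_k-\Lambda_j)/(\tilde\Lambda_k-\tilde\Lambda_j)$ is at least 1. If $l<N$, interlacing and telescoping give
$$
\prod_{j>l}\frac{\Lambda_l-\tilde\Lambda_j}{\Lambda_l-\Lambda_j}\ge\frac{\Lambda_l-\tilde\Lambda_{l+1}}{\Lambda_l}\ge1-\eta .
$$

For $j\le l$, each denominator is at most its larger term, and there are $2(l-1)$ numerators. A numerator involving two different indices is at least $1-\eta$ times its larger term. When $k<l$ there are two other numerators, $\tilde\Lambda_l-\Lambda_l$ and $\tilde\Lambda_k-\Lambda_k$. Each is at least $1-e^{-\beta\varepsilon}$ times its larger term. Thus
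$$
(O_t)_{lk}^2\ge(1-\eta)^{2\kappa}(1-e^{-\beta\varepsilon})^{2\cdot\mathbf 1\{k<l\}}E_{lk}(t). \tag{9}
$$

Now expand
$$
(\Phi_1O_1\cdots\Phi_aO_a)_{kr}=\sum_{k=k_0,k_1,\dots,k_a=r}\ \prod_{t=1}^a(\Phi_t)_{k_{t-1}k_{t-1}}(O_t)_{k_{t-1}k_t}. \tag{10}
$$
So $(X_{a,b})_{11}$ is a sum over pairs of sequences that start at a common index and end at 1. Distinct pairs give distinct monomials.

Take minimizing times $t_j$ for $\Gamma_k(a)$ and choose the sequence $k_t=1+\#\{j<k:t_j>t\}$. It is nonincreasing and has fewer than $\kappa$ jumps. The product of its factors (8) is $e^{-\beta\Gamma_k(a)}$. Choose the second sequence in the same way from $\Gamma'_k(b)$. The claim follows from (9) and $D_{kk}^2\ge(1-\eta)e^{-\beta\mu_k(0)}$, which holds because $\mu_k(0)\ge\gamma_k(1)$. ∎

Let $G^Y(a,b)$ be the last-passage time in $R_{a,b}$ over paths that stay in $Y$.

**Lemma 10.** *The families $(F(a,b))_{a,b}$ and $(G^Y(a,b))_{a,b}$ have the same law.*

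*Proof.* Let $\beta\to\infty$ with $N$ and $m$ fixed. Then $\beta^{-1}\log\|S_{a,b}\|^2\to G^Y(a,b)$ almost surely. By Proposition 8, it suffices to show that $\beta^{-1}\log\|X_{a,b}\|^2\to F(a,b)$ in probability for almost every fixed $(\mu,\nu)$.

The lower bound follows from Lemma 9 with $\kappa=N$ and the second part of Lemma 4.

For the upper bound, (7) gives $(O_t)_{lk}^2\sim E_{lk}(t)$ for $k\le l$, and all entries of $O_t$ have modulus at most 1. There are finitely many terms in (10). So it is enough to check, for every sequence $k=k_0,\dots,k_a=r$, that
$$
\mu_r(a)-\sum_{t=1}^a\ \sum_{k_t\le j<k_{t-1}}\gamma_j(t)\le\mu_1(a)-\Gamma_k(a).
$$

For $j<k$, let $t_j$ be the first time with $k_t\le j$. Then $\gamma_j(t_j)$ occurs in the double sum. If there is no such time, then $j<r$ and we set $t_j=a$. Since $\gamma_j(a)\le\mu_j(a)-\mu_{j+1}(a)$, these exceptional indices contribute at most $\mu_1(a)-\mu_r(a)$ in total. The times $t_j$ are admissible in the definition of $\Gamma_k(a)$, which proves the inequality. ∎

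### 5.4 Asymptotics

**Proposition 11.** *Let $N\to\infty$. Suppose $a,b,m$ are asymptotic to positive multiples of $N^{2/3}$, with $2a\le m$ and $b\le m$, and suppose $\beta N^{1/3}/\log N\to\infty$. Then*
$$
\mathbb P\big(G^Y(a,b)=G(R_{a,b})\big)\to1\qquad\text{and}\qquad\frac{H(R_{a,b})-F(a,b)}{N^{1/3}}\to0\ \text{ in probability.}
$$

*Proof.* A path that visits a vertex outside $Y$ lies in the union of the $b$ added rows and the $a$ added columns. By (F2), all such paths have weight at most $(2+o_{\mathbb P}(1))N$, whereas $G(R_{a,b})=(4+o_{\mathbb P}(1))N$. This proves the first claim. We prove the second in three steps.

*Step 1: the maximizing index in $F$ is tight.* For $\kappa\le k$ we claim
$$
\Gamma_k(2a)+\Gamma_\kappa(a)\le\Gamma_k(a)+\Gamma_\kappa(2a).
$$
Take minimizers $(t_j)_{j<k}$ and $(\tilde t_j)_{j<\kappa}$ for the two terms on the right. The times $\min(t_j,\tilde t_j)$ are admissible for $\Gamma_\kappa(a)$. The times $\max(t_j,\tilde t_j)$ for $j<\kappa$, together with $t_j$ for $j\ge\kappa$, are admissible for $\Gamma_k(2a)$. The total cost is unchanged, which proves the claim.

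It follows that $\Delta_k:=F_k(2a,b)-F_k(a,b)$ is nondecreasing in $k$. Therefore
$$
\max_{k\ge\kappa}F_k(a,b)\le F(2a,b)-\Delta_\kappa .
$$
By Lemma 10, the first claim (whose proof also applies to $2a$) and (F2),
$$F(2a,b)=F(a,b)+2a+O_{\mathbb P}(N^{1/3}).$$

Write $a\sim2^{5/3}xN^{2/3}$. By (F4), $(\Delta_\kappa-2a)/(2^{4/3}N^{1/3})$ converges in law to $\mathcal A[\kappa,2x]-\mathcal A[\kappa,x]$. Again by (F4), this limit tends to $+\infty$ in probability as $\kappa\to\infty$. Hence
$$
\lim_{\kappa\to\infty}\liminf_{N\to\infty}\mathbb P\Big(F(a,b)=\max_{k\le\kappa}F_k(a,b)\Big)=1. \tag{11}
$$

*Step 2: a lower bound on the conditional mean.* Fix $\kappa$ and take $\eta=N^{-1}$, $\varepsilon=N^{-3}$. The hypotheses of Lemma 9 hold with probability tending to 1. For the increments, this is (4). For the gaps, it follows from (F4), since the Airy lines do not touch and $\beta^{-1}\log N=o(N^{1/3})$.

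For large $N$ we have $\beta\ge1/N$, so $1-e^{-\beta\varepsilon}\ge N^{-4}/2$. Combine (5), Proposition 8, Lemma 9 and Lemma 4. With probability tending to 1,
$$
\mathbb E[H(R_{a,b})\mid\mu,\nu]\ge\max_{k\le\kappa}F_k(a,b)-C\kappa\beta^{-1}\log N .
$$
By (11), we conclude that
$$
\mathbb E[H(R_{a,b})\mid\mu,\nu]\ge F(a,b)-o_{\mathbb P}(N^{1/3}). \tag{12}
$$

*Step 3: equal laws force equality.* From each of $H(R_{a,b})$, its conditional mean, and $F(a,b)$, subtract $4N+2a+2b$ and divide by $N^{1/3}$. Call the results $\xi_N,\xi'_N,\xi''_N$. They are tight. Let $(\xi,\xi',\xi'')$ be a subsequential joint limit in law.

By (F2), $\xi_N$ is bounded in $L^4$, and hence so is $\xi'_N$. Their first two moments therefore converge.

The variable $H(R_{a,b})$ has the law of $G(R_{a,b})$, and $F(a,b)$ has the law of $G^Y(a,b)$. So $\xi$ and $\xi''$ have the same law, and $\mathbb E\xi'=\mathbb E\xi=\mathbb E\xi''$. Since $\xi'\ge\xi''$ by (12), we get $\xi'=\xi''$ almost surely. Finally, $\xi'_N$ is a conditional expectation of $\xi_N$, so
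$$
\mathbb E(\xi_N-\xi'_N)^2=\mathbb E\xi_N^2-\mathbb E(\xi'_N)^2\longrightarrow\mathbb E\xi^2-\mathbb E(\xi'')^2=0 .
$$
Thus $\xi=\xi''$ almost surely for every subsequential limit. ∎

## 6. Proof of Theorem 2

Rows are again numbered upward. The rescaled position of $(i,j)$ is $\big((j-i)/(2^{5/3}n^{2/3}),\,i/n\big)$.

Apply Lemma 7 with $\varepsilon=n^{-26}$ and take a union bound over $u<v<w$ in $[-n^2,n^2]^2$. With probability tending to 1, simultaneously for all these points,
$$
h_n(u,w)\ge h_n(u,v)+h_n(v,w)-e_n,\qquad e_n=\frac{C\log n}{\beta_nn^{1/3}}=o(1/\log n). \tag{13}
$$
On the same event, replacing $H$ by $\beta^{-1}\log|Z|^2$ changes $h_n$ by at most $e_n$. So it suffices to treat $H$.

**Step 1: small changes of the endpoints are negligible.** Suppose the rescaled positions of $(u_n,v_n)$ converge to $\omega=(x,s;y,t)\in\mathbb R^4_\uparrow$, and put $\xi_n=h_n(u_n,v_n)$. By Section 3, (F2) and (F3), $\xi_n\to\mathcal L(\omega)$ in law, with bounded moments. We claim that
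$$
\mathbb E|\xi_n-\mathcal H_n(\omega)|\to0. \tag{14}
$$

Let $\omega_\delta=(x,s+\delta;y,t-\delta)$. By (13), with probability tending to 1, $\xi_n$ is at least $\mathcal H_n(\omega_\delta)-2e_n$ plus the values of $h_n$ on two end pieces. Each of those values has bounded moments and converges in law to $\delta^{1/3}\chi$. Hence
$$\limsup_n\mathbb E(\mathcal H_n(\omega_\delta)-\xi_n)^+\le C\delta^{1/3}.$$

Also $\mathbb E\xi_n-\mathbb E\mathcal H_n(\omega_\delta)\to\mathbb E\mathcal L(\omega)-\mathbb E\mathcal L(\omega_\delta)$, which tends to 0 with $\delta$. So $\limsup_n\mathbb E|\xi_n-\mathcal H_n(\omega_\delta)|\to0$ as $\delta\to0$. The same holds with $\mathcal H_n(\omega)$ in place of $\xi_n$, and (14) follows.

**Step 2: the Airy sheet.** Fix $s<t$ and finitely many pairs $(x_r,y_r)$. Choose $x_0$ smaller than all the $x_r$ and $y_r$. The rectangle $R((x_0,s)_n,(x_0,t)_n)$ is a square of side $N\sim n(t-s)$. Add
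$$
b_r=\lfloor2^{5/3}n^{2/3}(x_r-x_0)\rfloor\ \text{rows below},\qquad a_r=\lfloor2^{5/3}n^{2/3}(y_r-x_0)\rfloor\ \text{columns on the right}.
$$
The rescaled corners of the resulting rectangle $R_{a_r,b_r}$ converge to $(x_r,s;y_r,t)$.

Take $m$ to be a large multiple of $N^{2/3}$. By Proposition 11, the vector $(H(R_{a_r,b_r}))_r$ is within $o_{\mathbb P}(n^{1/3})$ of $(F(a_r,b_r))_r$. By Lemma 10, the latter has the law of $(G^Y(a_r,b_r))_r$, which equals $(G(R_{a_r,b_r}))_r$ with probability tending to 1. Now (F3) and (14) show that $\mathcal H_n(\cdot,s;\cdot,t)\to\mathcal L(\cdot,s;\cdot,t)$ in finite-dimensional distributions.

**Step 3: all finite-dimensional distributions.** Let $\mathcal D\subset\mathbb R$ be any countable dense set. Let $\mathcal M$ be a subsequential limit in law of $\mathcal H_n$ restricted to $\mathcal D^4\cap\mathbb R^4_\uparrow$.

By Step 2, each $\mathcal M(\cdot,s;\cdot,t)$ has the law of $\mathcal L(\cdot,s;\cdot,t)$. These fields are independent over non-overlapping time intervals, because their prelimits use disjoint rows. By (13), for $r<s<t$,
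$$
\mathcal M(x,r;y,t)\ge\sup_{z\in\mathcal D}\,[\mathcal M(x,r;z,s)+\mathcal M(z,s;y,t)] .
$$
By (F3), both sides have the law of $\mathcal L(x,r;y,t)$. So they are almost surely equal.

For any finite set of times, $\mathcal M$ is therefore built from independent consecutive increments by the same rule as $\mathcal L$, and those increments have the same laws. Hence $\mathcal M$ has the law of $\mathcal L$ on $\mathcal D^4\cap\mathbb R^4_\uparrow$. Since $\mathcal D$ is arbitrary, all finite-dimensional distributions converge.

**Step 4: uniformity.** Fix a compact set $\mathcal K\subset\mathbb R^4_\uparrow$. We consider only lattice points whose rescaled positions lie in a fixed box containing a neighborhood of all endpoints occurring in $\mathcal K$. Let
$$
\mathcal G_\ell=\{(i,j):8^\ell\mid i,\ 4^\ell\mid j-i\},\qquad\delta_\ell=8^\ell/n .
$$
For $\ell\ge1$, an *$\ell$-link* is a pair $u<v$ in $\mathcal G_{\ell-1}$ whose rows differ by between $8^\ell$ and $2\cdot8^\ell$, and whose values of $j-i$ differ by at most $4^\ell$. Every point of $\mathcal G_{\ell-1}$ is linked to an earlier point and to a later point of $\mathcal G_\ell$.

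Fix a small $\delta>0$, and let $L=O(\log n)$ be the largest $\ell$ with $\delta_\ell\le\delta$. For $\ell\le L$ there are $O(\delta_\ell^{-5/3})$ $\ell$-links in the box. By (F2), each satisfies $\mathbb E|h_n|^{12}\le C\delta_\ell^4$, and hence $\mathbb P(h_n<-\delta_\ell^{1/6})\le C\delta_\ell^2$. So, outside an event of probability $O(\delta^{1/3})$, every $\ell$-link with $\ell\le L$ has $h_n\ge-\delta_\ell^{1/6}$.

Assume this and (13). Start from a lattice point $u\in\mathcal G_0$ and follow links of levels $1,\dots,L$, once backward and once forward. We reach points $u^-<u<u^+$ of $\mathcal G_L$, within rescaled distance $O(\delta^{2/3})$ of $u$, such that
$$
h_n(u^-,u),\ h_n(u,u^+)\ge-C\delta^{1/6}-Le_n .
$$
Since $Le_n\to0$, further use of (13) gives, uniformly over $\mathcal K$,
$$
h_n(u^+,v^-)-C\delta^{1/6}-o(1)\le h_n(u,v)\le h_n(u^-,v^+)+C\delta^{1/6}+o(1).
$$

Thus the oscillation of $\mathcal H_n$ on $\mathcal K$ at scale $\delta$ is at most $C\delta^{1/6}+o(1)$ plus the oscillation of $h_n$ at scale $C\delta^{2/3}$ over pairs of points of $\mathcal G_L$ near $\mathcal K$. The number of these pairs is bounded in $n$, and their rescaled positions converge along subsequences. By (14) and Step 3, the corresponding values converge jointly to values of the continuous field $\mathcal L$.

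Letting $n\to\infty$ and then $\delta\to0$ shows that $\mathcal H_n$ is asymptotically equicontinuous in probability. Together with Step 3, this proves Theorem 2. ∎

## 7. Proof of Proposition 3

Divide an $Mn\times Mn$ Gaussian matrix $A$ into $n\times n$ blocks $A^{kl}$. Convergence to $\mathcal L$ would imply, by the composition law,
$$
\|A\|^2\ge\sum_{k=1}^M\|A^{kk}\|^2-o_{\mathbb P}(n^{1/3}).
$$
Permuting block columns preserves both the norm and the law of $A$. So the same bound holds with $A^{k\tau(k)}$ in place of $A^{kk}$, for every permutation $\tau$.

Subtract $4Mn$, rescale, and pass to the limit. With independent Tracy–Widom variables $\chi_{kl}$, we get
$$
M^{1/3}\,\mathbb E\chi\ \ge\ \mathbb E\max_\tau\sum_k\chi_{k\tau(k)}\ \ge\ \sum_{k=1}^M\mathbb E\max(\chi_{11},\dots,\chi_{1k}),
$$
where the last inequality comes from choosing $\tau$ greedily, row by row. Since $\chi$ is unbounded above, the right side grows faster than linearly in $M$. This is a contradiction for large $M$. ∎
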